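# Double Points of Planar Droplets and Painlevé II Universality for Random Normal Matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the random normal matrix model with a general real-analytic potential when the topology of its droplet changes: the droplet is connected, and its boundary has double points. We prove that each double point multiplies the partition function by a Tracy–Widom distribution, and that the nearby eigenvalues are governed by the Painlevé II kernel. Contacts of higher order give the higher members of the hierarchy. The proof obtains the critical model from a model without boundary by a large number of Sato shifts, and evaluates the resulting determinant of spinor kernels.

*Key words:* random normal matrices; Tau function; Sato formula; Painlevé II; universality

*2020 Mathematics Subject Classification:* 60B20; 34M55; 30C40

## 1 Introduction

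The eigenvalues of a large random normal matrix fill a compact subset of the plane, called the droplet. When the parameters vary, two components may merge, or a hole may open to the outside. At the transition, two arcs of the boundary touch. A basic question is whether the model then behaves in a way which does not depend on the potential.

### 1.1 Goal and motivations

Our goal is to answer this question, both for the partition function and for the local correlations.

Universality is known in the bulk [3] and at regular boundary points [15, 21]. For analytic potentials, the singular boundary points are cusps and double points [32]. They were studied at the scale $n^{-1/2}$ in [4], but at that scale no eigenvalue is seen at the singular point itself. The study of Laplacian growth in physics [25, 33] suggests that double points are described by Painlevé II. This is what happens when two cuts merge in a hermitian matrix model [7, 14].

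In the plane, this picture has been confirmed for the potential $|z|^2-c\log|z-z_0|^2$. The orthogonal polynomials were obtained in [6], the critical kernel by Krüger, Lee and Yang [23], and the Tracy–Widom term of the free energy by Byun, Seo and Yang [11]. These works use a reduction to contour orthogonality, or a duality with Wishart matrices. Neither is available for a general potential, and to our knowledge universality has remained open.

We prove it in Theorems 3.3 and 3.4, for all analytic potentials whose critical droplet is connected and has neither cusps nor outposts. Any number of double points, of any order of contact, is allowed. The merging of two droplets into one is included.

Our determinantal formula resembles one of Borot and Eynard [9]. There, a Tau function can be deformed by adding simple poles to its spectral data (Sato shifts). Hirota equations then express any number of shifts as a determinant of a single spinor kernel, that of the undeformed model. Our formula involves a number of shifts proportional to $n$. The undeformed model fills the whole sphere and is not critical, and the shifts dig the complement of the droplet. In a suitable basis, the matrix under the determinant is the identity, except for overlaps where two boundaries touch. These overlaps are Airy functions.

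Other ingredients also have a history.

- Rougerie [31] used a determinant of Ginibre kernels to treat small, well separated holes.
- Designing a density from a prescribed Hele-Shaw flow comes from Ross and Witt Nyström [30].
- Our basis consists of approximate root functions in the sense of Hedenmalm and Wennman [20], which we build by Hedenmalm's $\bar\partial$-method [18].
- Lemma 6.1 follows the summation by parts of Ameur and Cronvall [2].

The final formula is a planar analogue of the Borodin–Okounkov identity [8].

### 1.2 Outline of the article

Section 2 describes the critical droplet and fills its gaps. In Section 3 we define the limiting objects and state the results. The determinantal formula is established in Section 4. We apply it to the partition function in Section 5 and to the correlators in Section 6. Section 7 compares the results with the solvable model. The non-critical factor of the partition function is computed in Appendix A.

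## 2 Geometry of the critical droplet

### 2.1 Notations and assumptions

We write $z=x+iy$, $dA=dx\,dy/\pi$, $\Delta=\partial\bar\partial$ and $\nabla^2=4\Delta$. Area integrals with no measure displayed are taken against $dx\,dy$.

Let $Q:\mathbb C\to\mathbb R\cup\{+\infty\}$ be lower semicontinuous, finite on some open set, with $\liminf_{z\to\infty}Q/\log|z|^2>1$. The partition function is
$$Z_{n,N}=\frac1{N!}\int_{\mathbb C^N}\prod_{i<j}|z_i-z_j|^2\prod_{i=1}^N e^{-nQ(z_i)}\,dA(z_i).$$
The points $z_i$ form a determinantal process. Its kernel $K_{n,N}(z,z')$ is the reproducing kernel of the polynomials of degree $<N$ in $L^2(e^{-nQ}dA)$, multiplied by $e^{-n(Q(z)+Q(z'))/2}$.

The equilibrium measure $\sigma$ minimizes $\int Q\,d\sigma-\iint\log|z-z'|\,d\sigma\,d\sigma$ among probability measures. We call $I$ the minimum, $S=\operatorname{supp}\sigma$ the droplet, and $U(z)=\int\log|z-z'|^2d\sigma(z')$. The components $G$ of $\widehat{\mathbb C}\setminus S$ are the *gaps*, and $G_\infty$ is the unbounded one.

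**Definition 2.1.** $Q$ is *admissible* if:

1. $Q$ is real-analytic and $\rho:=\Delta Q>0$ near $S$.
2. For some constant $\ell$, we have $Q-U-\ell\ge0$, with equality exactly on $S$.
3. $S$ is connected, and each Riemann map $g_G:\mathbb D\to G$ extends holomorphically across the unit circle, with nonzero derivative.
4. Every point of $\partial S$ has one preimage under these maps, except for finitely many *double points*, which have two.

Then $d\sigma=\rho\mathbf 1_S\,dA$. In view of [32], the last two conditions say that $S$ is connected and has no cusp.

Every such shape occurs, with any positive analytic $\rho$ of mass one. To see it, solve $\Delta R=\rho$ in a collar of each gap with zero Cauchy data, and set $R=0$ on $S$. Then take $Q=U+R$ on a small closed neighborhood of $S$, and $Q=+\infty$ elsewhere.

We mark the points $z_G=g_G(0)$, with $z_{G_\infty}=\infty$, and we put $\omega=1/|g_G'|$ on the unit circle. We assume that $0$ is interior to $S$. Constructions near $z_{G_\infty}$ are read in the coordinate $1/z$.

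The two preimages of a double point $p$ are its *sides*. They may belong to the same gap. For a side $e$, we denote by $\bar e$ the opposite side and by $\omega_e$ the value of $\omega$. The two analytic arcs through $p$ do not cross. So their distance at arclength $x$ from $p$ is $\delta_px^{2m_p}(1+O(x))$, with $\delta_p>0$ and $m_p\ge1$. We set
$$\Lambda_p=\big(2\rho(p)\,\delta_p\,n\big)^{1/(2m_p+1)}.$$

Let $D_p$ be a disc centered at $p$. Let $\widetilde G$ be the disc of radius $1+\varepsilon$, immersed in the sphere by $g_G$. It contains $G$, and we pull back functions to $\widetilde G$ without changing their names. For small $\varepsilon$, the immersion of $\bigsqcup\widetilde G$ is injective except over the $D_p$, where it has one sheet for each side. The discs $D_p$, then $\varepsilon$, then the number $\varepsilon_0$ below, are taken as small as needed.

### 2.2 Filling the gaps

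**Lemma 2.2.** *For each gap there are a smooth increasing family of Jordan domains $z_G\in G_t\subset\widetilde G$, $0<t\le1+\varepsilon_0$, with $G_1=G$, and a smooth function $\hat\rho>0$, with the following properties. Let $w_t:G_t\to\mathbb D$ be conformal, with $w_t(z_G)=0$ and $w_t'(z_G)>0$.*

1. *The curve $\Gamma_t=\partial G_t$ moves with normal velocity $|w_t'|/2\hat\rho$.*
2. *For small $t$, $G_t=\{|z-z_G|^2<t\}$ and $\hat\rho=1$ on $G_t$.*
3. *$\hat\rho=\rho$ near $\Gamma_1$. For $|t-1|\le\varepsilon_0$, $w_t$ is holomorphic in a fixed neighborhood of $G_1\cup\Gamma_1$.*

*Proof.* Near $t=1$, we look for $g=w_t^{-1}$ as the solution of
$$\partial_tg=wg'H,\qquad \operatorname{Re}H=\frac1{2\rho(g)|g'|^2}\quad\text{on }|w|=1,\tag{2.1}$$
where $H$ is holomorphic in $\mathbb D$ and $H(0)>0$. Consider the Banach algebras with norms $\sum|c_k|R^{|k|}$, for $R>1$ close to $1$. Since $\rho$ is analytic, $(g,g')\mapsto H$ is Lipschitz near the initial datum, uniformly in $R$. Differentiation has norm $O(1/(R-R'))$ from radius $R$ to radius $R'<R$. These are the hypotheses of the abstract Cauchy–Kovalevskaya theorem [28], applied to the pair $(g,g')$ as in [29]. It gives a solution for $|t-1|\le\varepsilon_0$.

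Thus $t$ is defined as a function near $\Gamma_1$, increasing along the rays $\arg w_1=\mathrm{const}$. We patch it with $(1+|w_1|)/3$ in the middle of $G$, and with $|z-z_G|^2$ near $z_G$, using monotone cutoffs in $|w_1|$. The three functions are correctly ordered where they overlap, so the radial derivative stays positive. The sublevel sets define $G_t$, and property 1 defines $\hat\rho$. It is smooth because Riemann maps depend smoothly on smooth curves. ∎

We extend $\hat\rho$ by $\rho$ on $S$. Property 1 says that, in $G$, the measure $\hat\rho\,dA$ is the integral over $t$ of the harmonic measures of $G_t$ seen from $z_G$. Hence $\hat\rho\,dA$ is a smooth area form on the sphere, of mass $d=1+\#\{\text{gaps}\}$. We define
$$R_t=-\int_0^t\mathbf 1_{G_\tau}\log|w_\tau|^2\,d\tau,\qquad \hat Q=U+\ell+\sum_GR^G_1+\sum_{G\ne G_\infty}\log|z-z_G|^2 .$$
We have $R_t>0$ in $G_t$ and $\Delta R_t=\hat\rho\mathbf 1_{G_t}-t\delta_{z_G}$. Therefore $\Delta\hat Q=\hat\rho$, and $\hat Q-d\log|z|^2$ is smooth at infinity.

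In a collar of each gap, $R_1$ and $Q-U-\ell$ have the same Laplacian and zero Cauchy data. So
$$\hat Q=Q+\sum_{G\ne G_\infty}\log|z-z_G|^2\qquad\text{near }S.\tag{2.2}$$

In $G_t$ we can write $\hat Q-R_t=\operatorname{Re}V_t$, where $V_t-2t\log w_t$ is holomorphic, and real at $z_G$. Differentiating $R_t$ gives
$$\partial_tV_t=2\log w_t.\tag{2.3}$$

We extend $w_t$ and $V_t$ smoothly across $\Gamma_t$, smoothly in $t$. For $t$ small or close to $1$ we use the holomorphic extensions. In every case their $\bar\partial$-derivatives vanish to infinite order on $\Gamma_t$. From now on, $R_t$ means $\hat Q-\operatorname{Re}V_t$ on both sides of $\Gamma_t$. In a collar of $\Gamma_t$ we then have
$$R_t=b_t^2,\qquad |\nabla b_t|^2=2\hat\rho\quad\text{on }\Gamma_t,\tag{2.4}$$
with $b_t$ smooth and positive in $G_t$.

## 3 The limiting Tau function and kernel

### 3.1 Definitions

For $m\ge1$ and any $c>0$, let
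$$\mathrm{Ai}_m(\xi)=\frac1{2\pi}\int_{\mathbb R+ic}\exp\Big(i\frac{X^{2m+1}}{2m+1}+i\xi X\Big)dX .$$
This entire function is real on $\mathbb R$, and is $O(e^{-c\operatorname{Re}\xi})$ on horizontal strips. Let $\mathsf a$ be the operator with kernel $\mathrm{Ai}_m(s+\xi+\xi')$ on $L^2(\mathbb R_+)$, and set
$$\tau_m(s)=\det(1-\mathsf a^2),\qquad \mathsf A=\begin{pmatrix}0&\mathsf a\\ \mathsf a&0\end{pmatrix}.$$
Then $\tau_1$ is the GUE Tracy–Widom distribution [34]. The $\tau_m$ are its analogues for the Painlevé II hierarchy [13, 24].

**Lemma 3.1.** *We have $\|\mathsf a\|<1$. In particular $\tau_m(s)>0$.*

*Proof.* The same kernel defines a unitary operator on $L^2(\mathbb R)$, and $\mathsf a$ is a compact self-adjoint compression of it. If $\mathsf ag=\pm g$, the image of $g$ under the unitary operator must vanish on $\mathbb R_-$. This image is an entire function, so $g=0$. ∎

We write $(1+\mathsf A)^{-1}=1+\mathsf M$. The kernel of $\mathsf M=-\mathsf A+\mathsf A(1+\mathsf A)^{-1}\mathsf A$ decays exponentially in both variables. For real $X$, set
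$$\Theta(X)=\frac{X^{2m+1}}{2m+1}+sX,\qquad \mathsf u^\pm(X,\xi)=\frac{e^{\mp i(\Theta(X)/2+\xi X)}}{\sqrt{2\pi}},\qquad \mathsf u=(\mathsf u^+,\mathsf u^-)^t.$$
The limiting kernel is
$$\mathsf K_{m,s}(X,X')=\frac{\sin\frac{\Theta(X)-\Theta(X')}2}{\pi(X-X')}-\iint_{\mathbb R_+^2}\mathsf u(X,\xi)^t\,\mathsf M(\xi,\xi')\,\overline{\mathsf u(X',\xi')}\,d\xi\,d\xi'.\tag{3.1}$$
The usual Gelfand–Levitan–Marchenko computation puts it in Christoffel–Darboux form. Below, $\sigma_1$ and $\sigma_3$ are Pauli matrices.

**Lemma 3.2.** *Let $\psi(X)=((1+\mathsf M)\mathsf u)(X,0)$ and $q(s)=(\mathsf a(1-\mathsf a^2)^{-1})(0,0)$. Then*
$$\mathsf K_{m,s}(X,X')=\frac{i\,\psi(X)^t\sigma_3\overline{\psi(X')}}{X-X'},\qquad \partial_s\psi=\Big(-\frac{iX}2\sigma_3+q\sigma_1\Big)\psi .$$

*Proof.* We have $\sigma_3\partial_\xi\mathsf A+\partial_{\xi'}\mathsf A\,\sigma_3=0$. Integrating by parts in $\mathsf M=-\mathsf A-\mathsf A\mathsf M$, we get
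$$\sigma_3\partial_\xi\mathsf M+\partial_{\xi'}\mathsf M\,\sigma_3=\mathsf M(\xi,0)\sigma_3\mathsf M(0,\xi').$$
Multiply (3.1) by $X-X'$, use $X\mathsf u=i\sigma_3\partial_\xi\mathsf u$, and integrate by parts. This gives the first formula.

Next, let $\mathsf v=(1+\mathsf M)\mathsf u$. Differentiating $(1+\mathsf A)\mathsf v=\mathsf u$ gives
$$(2\partial_s-\partial_\xi)\mathsf v=-\mathsf M(\xi,0)\psi,\qquad \sigma_3\partial_\xi\mathsf v=-iX\mathsf v+\mathsf M(\xi,0)\sigma_3\psi.$$
At $\xi=0$ these combine into the second formula. ∎

For $m=1$, $q$ is the Hastings–McLeod solution of $q''=sq+2q^3$ [34], and $\psi$ is the solution of the associated linear problem with $\psi\sim\mathsf u(X,0)$ as $s\to+\infty$. So in the variable $X/2$, $\mathsf K_{1,s}$ is the Painlevé II kernel of [7, 14].

### 3.2 Results

Let $Q$ be admissible, and let $r=n-N$. We let $n\to\infty$ with $r=O(n^{1/3})$, and we assume that $r/\Lambda_p$ has a finite limit for each double point $p\in\partial G_\infty$. For a side $e$ of $p$, we set
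$$s_e=\begin{cases}-\lim r\,\omega_e/\Lambda_p&\text{if $e$ belongs to }G_\infty,\\0&\text{otherwise,}\end{cases}\qquad s_p=s_e+s_{\bar e}.$$

The non-critical terms need some notation. Let $L=\log\rho$, and let $L^G$ be its bounded harmonic extension to $G$. Let $\mathsf k$ be the curvature of $\partial S$, with $S$ on the left. Let $\chi_S=2-\#\{\text{gaps}\}$ be the Euler characteristic of $S$. We define
$$\mathcal F=\frac1{48\pi}\int_S|\nabla L|^2-\frac1{32\pi}\int_S\nabla^2L-\frac1{24\pi}\oint_{\partial S}\mathsf kL\,|dz|+\sum_G\Big(\frac1{32\pi}\int_G|\nabla L^G|^2+\mathcal F_G\Big),$$
$$\mathcal F_G=\frac1{24\pi}\int_{\mathbb D}|\nabla\phi_G|^2\pm\frac{\phi_G(0)}6.$$
For a bounded gap, $\phi_G=\log|g_G'|$ and the sign is $+$. For $G_\infty$, $\phi_G=\log|w^2g_G'(w)|$ and the sign is $-$.

**Theorem 3.3.** *Let $\langle\cdot\rangle$ be the mean on $\partial G_\infty$ for the harmonic measure at infinity. Then*
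$$\log Z_{n,N}=F^{\rm reg}_{n,N}+\sum_p\log\tau_{m_p}(s_p)+o(1),$$
*where*
$$\begin{aligned}F^{\rm reg}_{n,N}={}&-n^2I+\frac N2\log\frac{2\pi}n-\frac n2\int L\,d\sigma+\chi_S\Big(\zeta'(-1)-\frac{\log n}{12}\Big)+\mathcal F\\&+r\Big(n\ell+\frac{\langle L\rangle}2\Big)+r^2\log\operatorname{cap}(S)-\frac{r^3}{6n}\Big\langle\frac{\omega^2}\rho\Big\rangle .\end{aligned}$$

The first line of $F^{\rm reg}_{n,N}$ has the form predicted for smooth droplets in [22, 36], and proved for radial potentials in [1, 10]. See [12] for recent non-radial examples.

**Theorem 3.4.** *Let $p$ be a double point. Let $\gamma$ be an arclength parametrization of one of the two arcs, with $\gamma(0)=p$, continued holomorphically. For real $X$ and $Y$, set*
$$z=\gamma\Big(\frac X{\Lambda_p}+\frac{iY}{2\sqrt{\rho(p)n}}\Big),$$
*and define $z'$ from $X',Y'$ in the same way. There are functions $\epsilon_n$ of modulus one such that, locally uniformly in $(X,Y,X',Y')$,*
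$$\frac{\epsilon_n(z)\overline{\epsilon_n(z')}\,K_{n,N}(z,z')}{2\pi\Lambda_p\sqrt{\rho(p)n}}\longrightarrow\frac{e^{-(Y^2+Y'^2)/4}}{\sqrt{2\pi}}\;\mathsf K_{m_p,s_p}(X,X').$$

All rescaled correlation functions therefore converge. In the limit, the coordinates $X$ form the determinantal process with kernel $\mathsf K_{m_p,s_p}$, and the coordinates $Y$ are independent standard Gaussians.

## 4 Determinantal formula

### 4.1 The reference spinor kernel

Choose a smooth function $\varphi$ on the sphere, equal to $-L/2$ near $S$ and to $0$ near the marked points. Let $\mathcal P$ be the space of polynomials of degree $<dn$, with the norm
$$\|P\|^2=\int|P|^2h\,dA,\qquad h=e^{-n\hat Q+\varphi}\sqrt{\hat\rho}.$$
Its elements are the spinors $P\sqrt{dz}$ with values in $\mathcal O(dn)$. The norm keeps its form under
$$P\to z^{dn-1}P(1/z),\qquad \hat Q\to\hat Q(1/z)+d\log|z|^2,\qquad \hat\rho\to|z|^{-4}\hat\rho(1/z).$$
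So $G_\infty$ can be treated like the other gaps.

Let $\hat K$ be the reproducing kernel of $\mathcal P$, and let $\mathcal T$ be the Gram determinant of the monomials. We use three standard facts on positive line bundles [26, 27, 35].

- **(B1)** For large $n$, the distance of a smooth section $u$ to $\mathcal P$ is $O(\|\bar\partial u\|)$.
- **(B2)** On compact subsets of $\mathbb C$, $|\hat K(z,z')|\sqrt{h(z)h(z')}\le Cne^{-c\sqrt n|z-z'|}$.
- **(B3)** Uniformly on the sphere, and in smooth compact families of data,
$$\hat K(z,z)h=n\hat\rho-\Delta\varphi-\frac1n\Delta\Big(\frac{\Delta\log\hat\rho+6\Delta\varphi}{12\hat\rho}\Big)+O(n^{-2})\hat\rho .$$

### 4.2 Sato shifts

Let $k_G=n$ for the bounded gaps, and $k_{G_\infty}=n+r$. Let $c_{G,k}(P)$ be the $k$-th Taylor coefficient of $P$ at $z_G$. The common kernel of the forms $c_{G,k}$, $0\le k<k_G$, is
$$\mathcal P_0=\Pi\cdot\{\text{polynomials of degree}<N\},\qquad \Pi=\prod_{G\ne G_\infty}(z-z_G)^n.$$
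Each condition is a Sato shift: it removes one particle and pins a unit charge at $z_G$. The next statement is the confluent form of the Hirota identity for these shifts (compare [9, Sections 7–9] and [5]).

**Proposition 4.1.** *Let $\mathcal D=\prod|z_G-z_{G'}|^{2n^2}$, the product being over unordered pairs of bounded gaps. Then*
$$Z_{n,N}=\mathcal T\,\mathcal D^{-1}\det\big[\langle c_{G,k},c_{G',l}\rangle_{\mathcal P^*}\big]\,\big(1+O(e^{-cn})\big).$$
*Let $K_0$ be the reproducing kernel of $\mathcal P_0$. Near $S$, the kernel $K_{n,N}$ equals $K_0(z,z')\sqrt{h(z)h(z')}$, up to conjugation by $\Pi/|\Pi|$ and an error $O(e^{-cn})$.*

*Proof.* By (2.2), the weights $e^{-nQ}$ and $|\Pi|^2h$ agree on a neighborhood $\mathcal N$ of $S$. Let $\deg P<N$. The mean value inequality on discs of radius $n^{-1/2}$ gives
$$|P|^2e^{-nQ}\le Cn\int_{\mathcal N}|P|^2e^{-nQ}dA\qquad\text{near }S.\tag{4.1}$$
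By the maximum principle in the gaps, $|P|^2e^{-n(U+\ell)}$ is bounded everywhere by $e^{o(n)}(1+|z|^2)^{|r|}$ times the same integral. Outside $\mathcal N$, both $Q-U-\ell$ and $\sum_G\mathbf 1_GR_1^G$ exceed $c\log(2+|z|)$. So the two weights define the same norm up to a factor $1+O(e^{-cn})$. This proves the claim on the kernels. It also shows that $Z_{n,N}$ may be replaced by the Gram determinant of the basis $(\Pi z^i)_{i<N}$ of $\mathcal P_0$.

Complete this basis by the $z^i$ with $i<\deg\Pi$, and by the $\Pi z^i$ with $N\le i<dn-\deg\Pi$. The result is a unitriangular transform of the monomial basis. Hence $\mathcal T$ is the product of the Gram determinants in $\mathcal P_0$ and in $\mathcal P/\mathcal P_0$.

On the added vectors, the matrix of the forms $c_{G,k}$ is block triangular. One block is a confluent Vandermonde matrix, and the other is unitriangular. Its determinant thus has squared modulus $\mathcal D$. So the Gram determinant in $\mathcal P/\mathcal P_0$ is $\mathcal D$ divided by that of the forms. ∎

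### 4.3 Approximate Baker–Akhiezer functions

Our constructions depend on a truncation order. We call a quantity *negligible* if it is $O(n^{-K})$, uniformly in all indices, where $K$ can be made as large as we wish by increasing that order.

Fix a gap, and put $t=(k+\frac12)/n$. Choose $t_0>0$ such that $G_{4t_0}$ is a round disc on which $\hat\rho=1$ and $\varphi=0$. For $t>t_0$ we use the ansatz
$$E=e^{nV_t/2+\alpha}\,(w_t'/w_t)^{1/2},\qquad\alpha=\alpha_0+n^{-1}\alpha_1+\cdots\quad\text{(finite sum)}.\tag{4.2}$$
The $\alpha_i$ are holomorphic in $G_t$, smooth across $\Gamma_t$, and smooth in $t$. We require $2\operatorname{Re}\alpha_0=-\varphi$ on $\Gamma_t$, and $\alpha_i(z_G)=0$ for $i\ge1$.

The function $E$ is single valued and vanishes to order $k$ at $z_G$. Moreover
$$|E|^2h=a\,e^{-nR_t},\qquad a=|w_t'/w_t|\sqrt{\hat\rho}\;e^{\varphi+2\operatorname{Re}\alpha}.\tag{4.3}$$
Let $\chi$ be a cutoff equal to $1$ near $\overline{G_t}$, and given by a fixed function of $b_t$ in a thin collar. By (2.4) and Laplace's method,
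$$\|\chi E\|^2=\sqrt{2\pi/n}\,\big(1+O(1/n)\big).\tag{4.4}$$
In this subsection, scalar products are taken on $\widetilde G$.

We set $u_k=\chi E/\|\chi E\|$ for $t>t_0$. For $t\le t_0$, write $\hat Q=|z-z_G|^2+\operatorname{Re}V$ on $G_{4t_0}$, with $V$ holomorphic. We then let $u_k$ be $\chi\,(z-z_G)^ke^{nV/2}$, normalized, where $\chi$ is radial, equals $1$ on $G_{2t_0}$, and is supported in $G_{3t_0}$. In both cases, $\kappa_k$ denotes the leading Taylor coefficient of $u_k$ at $z_G$.

**Proposition 4.2.** *The $\alpha_i$ can be chosen so that the following holds for $k,l\le k_G$.*

1. *$\sup|\bar\partial u_k|\sqrt h$ and $\langle u_l,u_k\rangle-\delta_{kl}$ are negligible.*
2. *There is a linear combination $f_k$ of $c_{G,0},\dots,c_{G,k}$ such that the form $P\mapsto\langle P,u_k\rangle-f_k(P)$ has negligible norm on $\mathcal P$.*
3. *The coefficient of $c_{G,k}$ in $f_k$ is $\kappa_k^{-1}$, with negligible relative error.*

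*Proof.* Let first $t>t_0$, and drop the index $t$. In the collar, $\bar\partial E/E=O(n|b|^j)$ for every $j$. Since $|b|^je^{-nb^2/2}=O(n^{-j/2})$, the bound on $\bar\partial u_k$ follows.

We look for a $\bar\partial$-primitive of $ae^{-nb^2}$ of the form
$$\Psi=B\int_{-\infty}^be^{-nx^2}dx+\frac Cn\,e^{-nb^2},\qquad B=\sum n^{-i}B_i,\quad C=\sum n^{-i}C_i.$$
Here the $B_iw/w'$ are holomorphic in $G_t$ and smooth across $\Gamma_t$, and the $C_i$ are smooth in the collar. Write $a=\sum n^{-i}a_i$. We need
$$a_i-\bar\partial C_{i-1}=(B_i-2bC_i)\,\bar\partial b,\qquad C_{-1}=0.$$
This has a smooth solution $C_i$ as soon as $B_i=(a_i-\bar\partial C_{i-1})/\bar\partial b$ on $\Gamma_t$.

By (2.4), $a_0/\bar\partial b=-\sqrt2\,w'/w$ on $\Gamma_t$, so we take $B_0=-\sqrt2\,w'/w$. For $i\ge1$ the condition reads
$$B_iw/w'=-2\sqrt2\operatorname{Re}\alpha_i+\gamma_i\qquad\text{on }|w|=1,$$
where $\gamma_i$ is known from the previous steps. We take for $\sqrt2\,\bar\alpha_i$ the part of $\gamma_i$ with negative Fourier modes. The right hand side then extends holomorphically to the disc, as required.

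We cut off $\Psi$ in the collar, so that it equals $0$ beyond the outer end and $\sqrt{\pi/n}\,B$ beyond the inner end. After this, $\bar\partial\Psi-\chi ae^{-nb^2}$ is a negligible multiple of $e^{-nb^2/2}$ in the collar. Also $|\Psi|\le Ce^{-nb^2}$ outside $G_t$.

Let $P$ be smooth on $\widetilde G$ and holomorphic in $G_t$. In the collar, $|P/E|e^{-nb^2/2}$ is comparable to $|P|\sqrt h$. On the rest of $G_t$, the norm of $E$ is exponentially small. Stokes' formula applied to $P\Psi/E$ therefore gives
$$\langle P,\chi E\rangle=-\sqrt{\frac\pi n}\operatorname*{Res}_{z_G}\frac{PB\,dz}E+O(\|\bar\partial P\|)+(\text{negligible})\cdot\|P\|.$$
We define $f_k(P)$ as the residue term divided by $\|\chi E\|$. Since $B/E$ has a pole of order at most $k+1$, this proves 2. Taking $P=u_l$ with $l>k$ gives the orthogonality. Taking $P=u_k$ gives 3.

Now let $t\le t_0$. Then $\bar\partial u_k$ is exponentially small. If $P$ is holomorphic in $G_{3t_0}$, angular integration shows that $\langle P,u_k\rangle$ is a multiple of the $k$-th Taylor coefficient of $Pe^{-nV/2}$. This gives 2 and 3, as well as the orthogonality to $u_l$ when $l+\frac12\ge3t_0n$. For smaller $l$, the construction is rotation invariant and gives $\alpha=0$. So $u_l$ is a radial multiple of $(z-z_G)^le^{nV/2}$, and it is orthogonal to $u_k$ if $l\neq k$. ∎

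### 4.4 Sum over sheets

From now on, the indices $k,l$ run over all pairs $(G,k)$ with $k<k_G$. For a side $e$ of $p$, let $u_k^e$ be the restriction of $u_k$ to the sheet of $e$. We view it as a function on $D_p$, equal to zero if $k$ belongs to another gap. We define
$$J_e:\ell^2\to L^2(D_p,h\,dA),\quad J_ec=\sum_kc_ku_k^e,\qquad \mathbf A=\sum_eJ_{\bar e}^*J_e .$$
Proposition 4.2 gives $\|J_e\|\le1+o(1)$. Let $P_k\in\mathcal P$ represent the form $f_k$, and let $\mathcal G_{lk}=\langle P_k,P_l\rangle$.

**Proposition 4.3.** *The matrix $\mathcal G-1-\mathbf A$ is negligible. So is $(P_k-u_k^e-u_k^{\bar e})\sqrt h$ on $D_p$. Moreover*
$$Z_{n,N}=\frac{\mathcal T}{\mathcal D}\prod_k|\kappa_k|^2\,\det\mathcal G\;(1+o(1)),\tag{4.5}$$
$$K_0(z,z')=\hat K(z,z')-\sum_{k,l}P_k(z)\,(\mathcal G^{-1})_{kl}\,\overline{P_l(z')}.\tag{4.6}$$

*Proof.* Let $\tilde u_k$ be the sum of $u_k$ over the sheets of $\widetilde G$. It is a smooth section on the sphere, and $\langle P,\tilde u_k\rangle=\langle P,u_k\rangle_{\widetilde G}$ for $P\in\mathcal P$. By (B1) and Proposition 4.2, $\|P_k-\tilde u_k\|$ is negligible. The Cauchy–Pompeiu formula on discs of radius $1/n$ turns this into a pointwise bound.

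In $\langle\tilde u_k,\tilde u_l\rangle$, the terms on equal sheets give $\delta_{kl}$ up to a negligible error. The terms on opposite sheets give $\mathbf A_{lk}$.

Finally, the $f_k$ are a triangular transform of the $c_{G,k}$. With Proposition 4.1 this gives (4.5). It also shows that the $P_k$ form a basis of $\mathcal P_0^\perp$, which gives (4.6). ∎

## 5 The Tau function at double points

### 5.1 Overlaps

Fix a double point, and drop the index $p$ from $m$, $s$, $\delta$ and $\Lambda$. Choose Euclidean coordinates in which $p=0$ and the common tangent is the real axis. Call the upper side $+$ and the lower side $-$. For a side $e$ of a gap $G$, set
$$\xi_k^e=\Big(k_G-k-\frac12\Big)\frac{\omega_e}\Lambda,\qquad\text{so that}\qquad \frac{n(1-t)\,\omega_e}\Lambda=\xi_k^e+s_e+o(1).\tag{5.1}$$
Let $\vartheta_k^e$ be the argument of $E$ at $e$ if $|t-1|\le\varepsilon_0$, and $0$ otherwise.

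**Proposition 5.1.** *The overlap $A_{lk}=\int_{D_p}u_k^+\,\overline{u_l^-}\,h\,dA$ satisfies*
$$|A_{lk}|\le C\Lambda^{-1}(1+\xi_k^++\xi_l^-)^{-3}.\tag{5.2}$$
*Uniformly for bounded $\xi_k^+$ and $\xi_l^-$,*
$$A_{lk}=e^{i(\vartheta_k^+-\vartheta_l^-)}\frac{\sqrt{\omega_+\omega_-}}\Lambda\Big(\mathrm{Ai}_m(s+\xi_k^++\xi_l^-)+o(1)\Big).\tag{5.3}$$

*Proof.* Let $t,t'$ correspond to $k,l$. If one of them is below $1-\varepsilon_0$, the two curves are a fixed distance apart and $A_{lk}$ is exponentially small.

Otherwise the curves are graphs $y=y_+(x,t)$ and $y=y_-(x,t')$, and
$$A_{lk}=\sqrt n\int a_{lk}\,e^{n\Phi}dA,\qquad\Phi=\tfrac12\big(V_t^++\overline{V_{t'}^-}\big)-\hat Q .$$
The amplitude $a_{lk}$ is compactly supported in $D_p$, and all its derivatives are bounded. Also $\operatorname{Re}\Phi=-\frac12(R^+_t+R^-_{t'})\le-c(y-y_+)^2$. By (2.4),
$$\partial\Phi=-\partial R_t^+=2i\rho_+(y-y_+),\qquad\bar\partial\Phi=-\bar\partial R^-_{t'}=-2i\rho_-(y-y_-),\tag{5.4}$$
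where the $\rho_\pm$ are smooth complex functions, equal to $\rho(p)$ at $z=0$, $t=t'=1$. So the smooth vector field $\mathcal L=\frac i2(\rho_+^{-1}\partial+\rho_-^{-1}\bar\partial)$ satisfies
$$\mathcal L\Phi=y_+-y_-.$$
The right hand side is the width of the neck, and does not depend on $y$.

Put $X=\Lambda x$, $W=2\rho(p)n(y_+-y_-)/\Lambda$ and $\Omega=1+X^{2m}+\xi_k^++\xi_l^-$. At $t=t'=1$ the width is $\delta x^{2m}(1+O(x))$. The curves move with positive velocities, equal to $\omega_\pm/2\rho(p)$ at $p$. Using (5.1), we obtain
$$W\ge c\,\Omega-C,\qquad|\partial_X^jW|\le C_j\Omega,$$
and, for bounded $\Omega$,
$$W=X^{2m}+s+\xi_k^++\xi_l^-+o(1).\tag{5.5}$$

Split the integral with a smooth function of $\Omega/T$, where $T$ is a large constant. In the part $\Omega\ge T$, we integrate by parts using $e^{n\Phi}=2\rho(p)W^{-1}\Lambda^{-1}\mathcal Le^{n\Phi}$. Each step gains a factor $\Omega^{-1}$. The integral in $y$ absorbs the factor $\sqrt n$. So, for every $j$, this part is at most
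$$C_j\Lambda^{-1}\int_{\Omega\ge T}\Omega^{-j}dX .$$
The part $\Omega\le2T$ is $O_T(\Lambda^{-1})$, and it vanishes unless $\xi_k^++\xi_l^-\le2T$. This proves (5.2).

We now evaluate the part $\Omega\le2T$. Along the curve $y=y_+$, formula (5.4) gives $n\,d\Phi/dX=-iW+o(1)$. In the vertical direction,
$$\partial_y\Phi=-2\rho_+(y-y_+)-2\rho_-(y-y_-).$$
Both $y_+-y_-$ and $y_+(0,t)$ are $O(\Lambda/n)=o(n^{-1/2})$. Hence, for bounded $\sqrt n\,(y-y_+)$,
$$n\Phi(z)-n\Phi(0)=-i\int_0^XW-2\rho(p)n(y-y_+)^2+o(1).$$
By (4.3) and (4.4), the value of $u_k^+\overline{u_l^-}h$ at $0$ is asymptotic to $e^{i(\vartheta^+_k-\vartheta^-_l)}\sqrt{n\rho(p)\omega_+\omega_-/2\pi}$. We integrate in $y$ by dominated convergence, insert (5.5), and let $T\to\infty$. This gives (5.3). ∎

### 5.2 Decoupling of the sides

Several sides may belong to one gap, and then the same indices $k$ take part in several overlaps. This happens when two droplets merge. The phases $\vartheta_k^e$ separate the contributions.

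**Lemma 5.2.** *Let $e\ne e'$ be sides of the same gap. Let $c=c^{(n)}$ be bounded in $\ell^1$, with $\sum|c_{k+1}-c_k|\to0$, and supported in $|k-n|=o(n)$ up to an error $o(1)$ in $\ell^1$. Then*
$$\Sigma:=\sum_ke^{i(\vartheta_k^e-\vartheta_k^{e'})}c_k\to0.$$

*Proof.* By (2.3) and (4.2), $e^{i(\vartheta^e_{k+1}-\vartheta^e_k)}\to w_1(e)$ when $k/n\to1$. Shifting $k$ by one gives $\Sigma=w_1(e)\overline{w_1(e')}\,\Sigma+o(1)$. Since $w_1(e)\ne w_1(e')$, the claim follows. ∎

Let $I_k^e$ be the interval of length $\omega_e/\Lambda_p$ centered at $\xi_k^e$. We define contractions $\iota_e:L^2(\mathbb R_+)\to\ell^2$ by
$$(\iota_eg)_k=e^{-i\vartheta_k^e}\,|I_k^e|^{-1/2}\int_{I_k^e}g$$
for $k$ in the gap of $e$, and $0$ for the other indices. They combine into a map $\iota:\bigoplus_eL^2(\mathbb R_+)\to\ell^2$. Let $\mathbb A=\bigoplus_p\mathsf A$ and $\mathbb M=\bigoplus_p\mathsf M$, with parameters $(m_p,s_p)$.

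**Proposition 5.3.** *We have $\det\mathcal G\to\prod_p\tau_{m_p}(s_p)$. Moreover $\iota^*\iota\to1$ weakly, and $\mathcal G^{-1}-1-\iota\mathbb M\iota^*\to0$ in Hilbert–Schmidt norm.*

*Proof.* We test $\iota_{e'}^*\iota_e$ on continuous functions with compact support. For $e=e'$ we get Riemann sums. For $e\neq e'$ the limit is $0$, either trivially or by Lemma 5.2. So $\iota^*\iota\to1$ weakly.

By Propositions 4.3 and 5.1, $\mathcal G-1-\iota\mathbb A\iota^*\to0$ in Hilbert–Schmidt norm. Since $\mathbb A$ and $\mathbb M$ are Hilbert–Schmidt, $\mathbb A(\iota^*\iota-1)\mathbb M\to0$ in the same norm. Together with $\mathbb A+\mathbb M+\mathbb A\mathbb M=0$, this gives the formula for $\mathcal G^{-1}$.

Write $\det\mathcal G=e^{\operatorname{tr}(\mathcal G-1)}\det_2\mathcal G$. The trace tends to $0$ by Proposition 5.1 and Lemma 5.2. The regularized determinant $\det_2$ is uniformly continuous on Hilbert–Schmidt balls, so we may approximate $\mathbb A$ by finitely many of its spectral components. The images under $\iota$ of the corresponding eigenvectors are asymptotically orthonormal. Hence
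$$\det{}_2\,\mathcal G\to\det{}_2(1+\mathbb A)=\prod_p\det(1-\mathsf a^2).\qquad∎$$

*Proof of Theorem 3.3.* Insert Proposition 5.3 in (4.5). The limit is nonzero by Lemma 3.1. The remaining factor is given by Proposition A.1. ∎

## 6 Correlators

We keep the notations of Section 5.1, with $+$ the side of the arc $\gamma$. We orient $\gamma$ by $\gamma'(0)=1$. This is no restriction, because the limit in Theorem 3.4 is invariant under a change of sign of all variables.

### 6.1 Two estimates

**Lemma 6.1.** *Let $z,z'$ lie in a fixed thin collar of $\Gamma_1$ in $\widetilde G$, with $b_1(z')=O(n^{-1/2})$. Assume that $\varpi=\arg(w_1(z)/w_1(z'))\in[-\pi,\pi]$ is nonzero. Set $\Upsilon_k=u_k(z)\overline{u_k(z')}\sqrt{h(z)h(z')}$. Then*
$$\sum_{k<k_G}\Upsilon_k=\frac{\Upsilon_{k_G-1}}{1-e^{-i\varpi}}+O\big(\varpi^{-2}e^{-cnb_1(z)^2}\big).$$

*Proof.* The terms with $t<1-\varepsilon_0$ are exponentially small. For the others,
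$$|\Upsilon_k|\le C\sqrt n\,e^{-cn(b_1(z)^2+(1-t)^2)}.$$
So we may replace $\|\chi E\|^2$ by its leading term (4.4), within the stated error. Then $\Upsilon_k=\sqrt n\,e^{ik\varpi}F(k)$, where $F$ is an exponential times an amplitude which is smooth in $t$.

By (2.3), the $k$-derivative of the exponent is
$$\log w_t(z)+\overline{\log w_t(z')}-i\varpi=O\big(|b_1(z)|+|1-t|+n^{-1/2}\big),$$
and its second derivative is $O(1/n)$. Thus $|F^{(j)}|\le Cn^{-j/2}e^{-c'n(b_1(z)^2+(1-t)^2)}$ for $j\le2$. Two summations by parts give the result. ∎

Let $V^\circ=V_1^+-i\operatorname{Im}V_1^+(p)$. It is holomorphic in $D_p$, where $|e^{nV^\circ}|\,h=e^{-nR_1^+}$.

**Lemma 6.2.** *For $P\in\mathcal P_0$ and $|z|\le T/\Lambda$, we have $|P^2e^{-nV^\circ}|(z)\le C_T\sqrt n\,\Lambda\,\|P\|^2$.*

*Proof.* Let $\|P\|=1$. On each side, consider the function $E$ of (4.2) with $k=k_G$. Then $P/E$ is holomorphic in $G_t$. By (4.3), its $L^2$ norm on $1-n^{-1/2}<|w_t|<1$ is bounded. Circular means of $|P/E|^2$ increase with the radius, so the mean at radius $1-n^{-1/2}$ is $O(\sqrt n)$. Hence $|P/E|^2\le C\sqrt n/\operatorname{dist}(z,\Gamma_t)$ at the points of $G_t$ where this distance exceeds $Cn^{-1/2}$.

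We now restrict to the window $|z|\le(T+1)/\Lambda$. The holomorphic function $(V_1^+-V_1^-)'=2\partial(R_1^--R_1^+)$ can be evaluated on $\Gamma_1^+$ using (5.4). This gives
$$(V_1^+-V_1^-)'(z)=-4i\rho(p)\,\delta\,z^{2m}(1+O(z)).\tag{6.1}$$
By (6.1) and (2.3), $|E|^2$ is comparable to $|e^{nV^\circ}|$ in the window, for both sides. Both curves $\Gamma_t$ stay within $O(\Lambda/n)$ of $\Gamma_1^+$ there. At distance $O(n^{-1/2})$ from $\Gamma_1^+$, we use (4.1) instead. Altogether, throughout the window,
$$|P^2e^{-nV^\circ}|\le C\sqrt n/\operatorname{dist}(z,\Gamma_1^+).$$
The logarithm of the left hand side is subharmonic. Averaging it over discs of radius $1/\Lambda$ proves the lemma. ∎

### 6.2 Proof of Theorem 3.4

For complex $X$ and $X'$, put $z=\gamma(X/\Lambda)$, $z'=\gamma(X'/\Lambda)$, and
$$\mathbf K_n(X,X')=\frac{e^{-nV^\circ(z)/2}\,K_0(z,z')\,e^{-n\overline{V^\circ(z')}/2}}{\Lambda\sqrt{2\pi\rho(p)n}} .$$
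These functions are holomorphic in $(X,\overline{X'})$. By Lemma 6.2 they are locally bounded, hence equicontinuous. The points of the theorem correspond to $\operatorname{Im}X=O(\Lambda/\sqrt n)\to0$, and there $nR_1^+\to Y^2/2$. So it suffices to prove, for fixed real $X\ne X'$, that
$$\mathbf K_n(X,X')\to e^{i\eta(X)-i\eta(X')}\,\mathsf K_{m,s}(X,X'),\qquad\eta(X)=\tfrac12\Theta(X)-s_+X .\tag{6.2}$$

For $e=\pm$, define the vectors
$$v_k^e(X)=\frac{u_k^e(z)\,e^{-nV^\circ(z)/2}}{\big(\Lambda\sqrt{2\pi\rho(p)n}\big)^{1/2}},\qquad v=v^++v^-.$$
By (4.3), $|v_k^e|\le C\Lambda^{-1/2}$. At $p$, the derivative of $\log w_1$ on the side $\pm$ is $\pm i\omega_\pm$. Hence (2.3), (5.1) and (6.1) give, for bounded $\xi_k^e$,
$$v_k^e(X)=e^{i\vartheta_k^e}\sqrt{\omega_e/\Lambda}\;\big(e^{i\eta(X)}\mathsf u^e(X,\xi_k^e)+o(1)\big).\tag{6.3}$$

In (4.6), the term $\hat K$ does not contribute, by (B2) and because $\sqrt n/\Lambda\ge cn^{1/6}$. Writing $v=v(X)$ and $v'=v(X')$, we get
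$$\mathbf K_n=-v^t\,\overline{v'}+v^t\mathbf A\overline{v'}-v^t\mathbf A\,\mathcal G^{-1}\mathbf A\overline{v'}+o(1).$$
We treat the three terms in turn, omitting the common factor $e^{i\eta(X)-i\eta(X')}$.

*First term.* Apply Lemma 6.1. On equal sides, $\varpi\sim\pm\omega_\pm(X-X')/\Lambda$, and the normalized error is $O(\Lambda/\sqrt n)$. On opposite sides of the same gap, $\varpi$ stays away from $0$, and the contribution is $O(1/\Lambda)$. The limit is therefore
$$-\sum_\pm\frac{\mathsf u^\pm(X,0)\,\overline{\mathsf u^\pm(X',0)}}{\pm i(X-X')}=\frac{\sin\frac{\Theta(X)-\Theta(X')}2}{\pi(X-X')}.$$

Let $f\ne e$ be any other side, of any double point. By Lemma 6.1, the sum of the $\Upsilon_k$ is $O(\sqrt n\,e^{-cnb_1^2})$ on the sheet of $f$. Its $L^2$ norm is thus $O(n^{1/4})$, which means
$$\|J_f\overline{v^e}\|=O(\Lambda^{-1/2}).\tag{6.4}$$

*Second term.* By (6.4), the other double points contribute $O(1/\Lambda)$. The contribution of $p$ is a double sum, which is dominated thanks to (5.2). We insert (5.3) and (6.3).

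When the sides of $v$ and $v'$ match those of the overlap, the phases cancel and we get a Riemann sum. Otherwise the term either vanishes, or contains a phase $e^{\pm i(\vartheta_k^+-\vartheta_k^-)}$ and tends to $0$ by Lemma 5.2. The limit is $\iint\mathsf u^t\mathsf A\,\overline{\mathsf u}$.

*Third term.* In the same way, (5.2), (5.3), (6.3) and (6.4) give
$$\mathbf A\overline{v'}=e^{-i\eta(X')}\,\iota\,\mathsf A\,\overline{\mathsf u(X',\cdot)}+o(1)\quad\text{in }\ell^2,$$
and likewise for $v$. By Proposition 5.3, the limit is $-\iint\mathsf u^t\mathsf A(1+\mathsf A)^{-1}\mathsf A\,\overline{\mathsf u}$.

The last two limits add up to $-\iint\mathsf u^t\mathsf M\,\overline{\mathsf u}$. Comparing with (3.1), we obtain (6.2). ∎

## 7 Comparison with the solvable model

Take $Q=|z|^2-c\log|z-z_0|^2$ with $z_0=\sqrt{1+c}-\sqrt c$. The droplet is a disc of radius $\sqrt{1+c}$ with an internally tangent disc of radius $\sqrt c$ removed. Here $m=1$ and $\chi_S=0$, and our formulas give
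$$\mathcal F=\frac1{12}\log\frac c{1+c},\qquad s=\lim\frac{N-n}{n^{1/3}\sqrt{1+c}}\Big(\frac1{\sqrt c}-\frac1{\sqrt{1+c}}\Big)^{-1/3}.$$
For integer $cn$, the duality used in [11] expresses the critical factor as a probability: that the smallest eigenvalue of a complex Wishart matrix, with dimensions $cn$ and $N+cn$, exceeds $nz_0^2$. The soft edge scaling of that eigenvalue gives the same value of $s$.

There is also a formal check. As $s\to-\infty$, one has $\tau_1(s)\sim2^{1/24}e^{\zeta'(-1)}|s|^{-1/8}e^{-|s|^3/12}$ [17]. For $|s|$ of order $n^{2/3}$, which lies outside the range of our theorem, this contributes $\zeta'(-1)-\frac1{12}\log n$. This matches the increase of $\chi_S$ by one when a neck breaks.

## 8 Conclusion

At a double point, the potential enters the critical behavior only through the order of contact, the scale factors and the parameter $s_p$. The answer is the same whether two droplets merge or a hole opens.

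We have not treated cusps, outposts, or critical droplets with further components away from the transition. In the last case some gap is not simply connected, and we expect a Theta function of the filling fractions, as in [9], to multiply our formula. At a cusp the curves $\Gamma_t$ themselves degenerate, so the ansatz (4.2) would have to be replaced.

## A The regular factor

**Proposition A.1.** *We have $\log\big(\mathcal T\mathcal D^{-1}\prod_k|\kappa_k|^2\big)=F^{\rm reg}_{n,N}+o(1)$.*

*Proof.* We write $\equiv$ for equality up to $o(1)$ and a constant multiple of $n^2$. Let $\hat L=\log\hat\rho$. For a domain $\mathcal O$, set
$$\mathcal S(\mathcal O)=\frac1{96\pi}\int_{\mathcal O}|\nabla\hat L|^2+\frac1{24\pi}\oint_{\partial\mathcal O}\mathsf k\hat L\,|dz|.$$
If $\mathcal O$ is unbounded, we take the limit over its intersections with large discs. This functional is additive. Let $\hat L_\infty=\lim_{z\to\infty}(\hat L+4\log|z|)$.

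**The sphere.** We integrate (B3) along a path of metrics, as in [16]. We start from $\hat Q=d\log(1+|z|^2)$ and $\varphi=0$. There $\|z^j\|^2=\sqrt d\,j!\,(dn-1-j)!/(dn)!$, and the asymptotics of the Barnes function give
$$\log\mathcal T\equiv\frac{dn}2\log\frac{2\pi}n-\frac{\log(dn)}6+2\zeta'(-1)-\frac1{12}.$$
For this metric, $\mathcal S_0:=\mathcal S(\mathbb C)+\hat L_\infty/12$ equals $(\log d-1)/6$.

The variation of $\log\mathcal T$ is the integral of the variation of $\log h$ against $\hat K(z,z)h\,dA$. First we vary $\hat Q$ linearly, with $\varphi=0$. By (B3), the term of order $n$ vanishes, and the term of order one is
$$\frac1{48\pi}\int\dot{\hat L}\,\nabla^2\hat L=-\dot{\mathcal S}_0.$$
Then we switch on $\varphi$. The result is
$$\log\mathcal T\equiv\frac{dn}2\log\frac{2\pi}n+n\int\varphi\hat\rho\,dA-\frac{\log n}6+2\zeta'(-1)-\frac14-\mathcal S_0+\frac1{8\pi}\int|\nabla\varphi|^2.\tag{A.1}$$

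**One gap.** We use the coordinates $\log w_t=y+i\theta$, and write $\langle\cdot\rangle_t$ for the mean over $\theta$ on $\Gamma_t$. Let $\varrho=e^\lambda$ be the density of $\hat\rho\,dA$ in these coordinates. Let $\nu=\varphi+2\operatorname{Re}\alpha_0$, which vanishes on $\Gamma_t$.

The equation $\nabla^2R_t=4\varrho$ gives, with coefficients evaluated at $y=0$,
$$R_t=2\varrho y^2+\tfrac23\varrho\lambda_yy^3+\tfrac16\varrho(\lambda_{yy}+\lambda_y^2-\lambda_{\theta\theta}-\lambda_\theta^2)y^4+\cdots$$
We apply Laplace's method with the amplitude $e^{\nu+\lambda/2}$. The term $\alpha_1$ does not contribute, since it has mean zero. We find
$$\|\chi E\|^2=\sqrt{\frac{2\pi}n}\Big(1+\frac{\mathsf c(t)}n+O(n^{-2})\Big),\qquad \mathsf c=\Big\langle\frac1{4\varrho}\Big(\frac{\nabla^2\varphi+\nu_y^2}2+\frac{\nabla^2\lambda+\lambda_\theta^2}8-\frac{\lambda_y^2}{24}\Big)\Big\rangle_t .$$
Therefore, for $t>t_0$,
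$$\log|\kappa_k|^2=n\beta(t)-\langle\varphi\rangle_t-\frac12\log\frac{2\pi}n-\frac{\mathsf c(t)}n+O(n^{-2}),\tag{A.2}$$
where $\beta(t)=\hat Q(z_G)+\int_0^t\log|w_\tau'(z_G)|^2d\tau$.

Equation (2.1) holds for all $t$, with $\hat\rho$ in place of $\rho$. It says that $\partial_tw_t=-w_tH$, where the harmonic function $v=\operatorname{Re}H$ equals $1/2\varrho$ on $\Gamma_t$. In particular $\beta''=-\langle1/\varrho\rangle_t$.

Set $\mu=\lambda-2y=\hat L-\log|w_t'|^2$, and
$$T(t)=\frac1{96\pi}\int_{G_t}|\nabla\mu|^2+\frac1{24\pi}\oint_{\Gamma_t}\mu\,d\theta .$$
At fixed $z$ we have $\partial_t\mu=2(v+v_y)$, which is harmonic. Hence
$$\frac d{dt}\int_{G_t}|\nabla\mu|^2=\oint\big(v|\nabla\mu|^2+4\mu(v_y-v_{\theta\theta})\big)d\theta,\qquad\frac d{dt}\oint\mu\,d\theta=\oint(2v+v\mu_y-v_y\mu)\,d\theta .$$
Since $v_\theta=-\lambda_\theta v$ on $\Gamma_t$, this yields $96\pi T'=\oint v(\lambda_y^2+4-3\lambda_\theta^2)\,d\theta$. Comparing with $\mathsf c$, we get
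$$-\frac{\beta''}{24}-\mathsf c=T'-\Big\langle\frac1{4\varrho}\Big(\frac{\nabla^2\varphi+\nu_y^2}2+\frac{\nabla^2\lambda}8\Big)\Big\rangle_t.\tag{A.3}$$

The measure $\langle\,\cdot\,/4\varrho\rangle_t\,dt$ is $dy\,d\theta/4\pi$ on the strip swept by $\Gamma_t$. Also $\frac d{dt}\int_{G_t}|\nabla\nu|^2=\oint v\nu_y^2\,d\theta$, because $\partial_t\nu$ is harmonic and $\nu$ vanishes on $\Gamma_t$. At $t=1$, we have $\int_G|\nabla\nu|^2=\int_G\big(|\nabla\varphi|^2-\frac14|\nabla L^G|^2\big)$.

For $t\le t_0$, $|\kappa_k|^2$ equals $e^{n\hat Q(z_G)}n^{k+1}/k!$ up to an exponentially small relative error, and $T(t)=\frac1{12}\log t$. If these indices are $k<\tau n$, they contribute
$$n^2\int_0^\tau\beta-\frac{\tau n}2\log\frac{2\pi}n+\frac{\log n}{12}+T(\tau)-\zeta'(-1)+o(1).$$
We sum (A.2) over $\tau n\le k<n$ by the midpoint Euler–Maclaurin formula. The term of order one is the integral of (A.3) from $\tau$ to $1$. Altogether,
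$$\begin{aligned}\sum_{k<n}\log|\kappa_k|^2\equiv{}&-\frac n2\log\frac{2\pi}n-n\int_G\varphi\hat\rho\,dA+\frac{\log n}{12}-\zeta'(-1)+T(1)\\&-\frac1{32\pi}\int_G\nabla^2(\hat L+4\varphi)+\frac1{32\pi}\int_G\big(|\nabla L^G|^2-4|\nabla\varphi|^2\big).\end{aligned}\tag{A.4}$$

**Summation.** For a bounded gap, $\mu=\hat L+2\phi_G$, and the curvature form of $\partial G$ is $(1+\partial_y\phi_G)\,d\theta$. Green's formula gives $T(1)=\mathcal S(G)+\mathcal F_G$.

For $G_\infty$, we have $\mu=\hat L+2\phi_G-4y$. The same computation on $\varepsilon<|w|<1$, followed by $\varepsilon\to0$, gives $T(1)=\mathcal S(G)+\mathcal F_G+\hat L_\infty/12$. Therefore
$$\sum_GT(1)-\mathcal S_0=\sum_G\mathcal F_G-\mathcal S(S).$$

Moreover $\int_{\mathbb C}\nabla^2(\hat L+4\varphi)=-8\pi$, which cancels the term $-\frac14$ in (A.1). We add (A.1) and (A.4) for all gaps, and use $\varphi=-L/2$ on $S$. This gives $F^{\rm reg}_{n,n}$, except for the coefficient of $n^2$. That coefficient is $-I$, by (4.5), Proposition 5.3 and the classical limit $n^{-2}\log Z_{n,n}\to-I$ [19].

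It remains to add or remove the $|r|$ indices of $G_\infty$ between $n$ and $n+r$. For this gap,
$$\beta(1)=\ell,\qquad\beta'(1)=2\log\operatorname{cap}(S),\qquad\beta''(1)=-\langle\omega^2/\rho\rangle,\qquad\langle\varphi\rangle_1=-\langle L\rangle/2 .$$
Since $r=O(n^{1/3})$, summing (A.2) over these indices gives $F^{\rm reg}_{n,N}-F^{\rm reg}_{n,n}+o(1)$. ∎
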